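\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The cluster value problem]
{The Cluster Value Problem and Cauchy's Integral Formula with weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46J15, 46G20, 32A38, 32W05}
\keywords{Cluster values, bounded holomorphic functions, Cauchy integral, Hilbert ball.}

\begin{abstract}
We prove the cluster value theorem for the algebra $H^\infty$ of the unit ball of a Hilbert space, and of $\ell_p$ for $1<p<\infty$. The main step is to localize bounded holomorphic functions in finitely many coordinates while keeping control of all the others. We treat one coordinate at a time, by a Cauchy integral whose weight acts as a dilation of the remaining variables. We also show that the cluster value problem has a negative answer in general: every infinite-dimensional complex Banach space carries norms, arbitrarily close to the given one, for which the theorem fails.
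\end{abstract}

\maketitle

\section{Introduction}

The spectrum of the algebra of bounded holomorphic functions on a domain splits into fibers over the closure of that domain. One would like to know whether the fiber over a point is governed by the behavior of the functions near that point. For the unit ball of a Banach space this weak form of the corona problem is known as the cluster value problem. Let us state it precisely.

Let $X$ be a complex Banach space with open unit ball $B$. We write $H^\infty(B)$ for the algebra of bounded holomorphic functions on $B$, and $A_u(B)$ for the subalgebra of uniformly continuous ones. Both contain $X^*$. So each character $\phi$ of either algebra restricts to a point $\phi|_{X^*}$ of the closed unit ball of $X^{**}$.

\begin{defn}
Let $H$ be $H^\infty(B)$ or $A_u(B)$, and let $x\in X^{**}$, $\|x\|\le 1$. The fiber $M_x$ consists of the characters $\phi$ of $H$ with $\phi|_{X^*}=x$. The cluster set $\Cl(f,x)$ of $f\in H$ consists of all limits of $f(z_\alpha)$, where $(z_\alpha)$ is a net in $B$ that converges weak-star to $x$. The cluster value theorem holds for $H$ at $x$ if
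\begin{equation}\label{eq:cvt}
\Cl(f,x)=\{\phi(f):\phi\in M_x\}\qquad\text{for all } f\in H .
\end{equation}
\end{defn}

The inclusion ``$\subset$'' is always true, by compactness of the spectrum. The problem, raised by Aron, Carando, Gamelin, Lassalle and Maestre \cite{ACGLM}, is to decide on the other one. Our main result does so for the most basic reflexive spaces:

\begin{thm}\label{thm:main}
Let $1<p<\infty$ and $X=\ell_p(\Lambda)$, where $\Lambda$ is any set. Then the cluster value theorem holds for $H^\infty(B)$ at every point of $\ol B$. In particular, it holds on the ball of every complex Hilbert space.
\end{thm}

We deduce it from a statement about algebras of germs. Pick finitely many coordinates of $\ell_p(\Lambda)$ and call them $z_1,\dots,z_n$.

\begin{defn}\label{defn:germs}
For $x\in\ol B$, $0\le j\le n$ and $\eps>0$, let
$$B_j(\eps):=\{z\in B: |z_i-x_i|<\eps \text{ for } 1\le i\le j\}.$$
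Let $\A_j$ be the direct limit of the algebras $H^\infty(B_j(\eps))$ as $\eps\to0$. Thus $\A_0=H^\infty(B)$.
\end{defn}

\begin{thm}\label{thm:local}
Let $X=\ell_p(\Lambda)$, $1<p<\infty$, and $x\in\ol B$. Then restriction induces an isomorphism of algebras
$$H^\infty(B)\Big/\sum_{i=1}^n (z_i-x_i)H^\infty(B)\ \cong\ \A_n\Big/\sum_{i=1}^n(z_i-x_i)\A_n .$$
\end{thm}

The proof uses the exact shape of the ball. This cannot be avoided, because the general problem has a negative answer:

\begin{thm}\label{thm:fail}
Let $X$ be any infinite-dimensional complex Banach space and $0<\eps<1$. There is an equivalent norm on $X$, with open unit ball $B'$, such that
$$(1-\eps)B\subset B'\subset(1+2\eps)B$$
and such that the cluster value theorem for $H^\infty(B')$ fails at some point. For $X=\ell_p$, $1<p<\infty$, this point can be taken to be the origin.
\end{thm}

So the theorem holds on the Hilbert ball, but can be destroyed by arbitrarily small convex perturbations of it. The same mechanism applies to the smaller algebra:

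\begin{thm}\label{thm:fail'}
There is a Banach space isomorphic to $L^4[0,1]$ on whose ball \eqref{eq:cvt} fails at some point, both for $A_u(B)$ and for $H^\infty(B)$, with $f$ a homogeneous polynomial of degree four.
\end{thm}

Let us compare this with earlier work. For the disc, \eqref{eq:cvt} is due to I.~J.~Schark \cite{Sch}. Gamelin proved it for planar domains and their finite products \cite{Ga1,Ga2}, and McDonald for the Euclidean ball of $\C^n$ \cite{McD}. In infinite dimensions, \cite{ACGLM} proves it for $H^\infty$ on the ball of $c_0$. For $A_u$, the same paper treats Hilbert space, and the origin of spaces with a shrinking $1$-unconditional basis. Johnson and Ortega Castillo proved it for $H^\infty$ on the ball of $C(K)$ with $K$ scattered \cite{JO1}, and they reduced the separable problem to $\ell_1$-sums of finite-dimensional spaces \cite{JO2}. To our knowledge, the problem for $H^\infty$ was open on every infinite-dimensional reflexive space, Hilbert space included, and no ball was known on which \eqref{eq:cvt} fails. We do not decide the cases of $\ell_1$ and of $L^p[0,1]$, $p\ne2$, with their usual norms.

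One point needs to be made explicit. In \cite{CGMS}, a cluster value theorem for $A_u(B)$ is stated for all spaces whose dual has the bounded approximation property. Theorem \ref{thm:fail'} is not compatible with that statement in this generality. We have not examined where the discrepancy arises; our example is elementary and is verified in full below. Theorems \ref{thm:main}, \ref{thm:local} and \ref{thm:fail} concern $H^\infty$ and are independent of this question.

\vspace{2mm}
In finite dimensions one can derive \eqref{eq:cvt} from sup-norm estimates for $\dq$. On a Hilbert ball these are not available: by an example of Coeur\'e, there are closed $(0,1)$-forms of class $C^1$ which are nowhere exact (see \cite{Le}). We use instead the method of Ruppenthal \cite{Ru}, who solves $\dq$ with weights along normal crossings by applying cut-off functions and the operators
\begin{equation}\label{eq:ru}
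\beta\ \mapsto\ \frac1\pi\int \Big(\frac t\zeta\Big)^k\,\frac{\beta(\zeta)}{t-\zeta}\,dA(\zeta)
\end{equation}
to one coordinate after another. The factor $(t/\zeta)^k$ is holomorphic in $t$ and equals $1$ for $t=\zeta$. It therefore leaves the equation untouched, while it carries the weight from $\zeta$ to $t$. On the ball of $\ell_p$ we meet infinitely many weights at once, one for each degree $k$ of homogeneity in the remaining variables $y$. They can all be handled by the powers $\lambda^k$ of a single function $\lambda(\zeta,t)$, so the weighted kernels add up to the substitution $y\mapsto\lambda y$. No integration in $y$ takes place, and its dimension is irrelevant.

Some other ingredients also have a history. The function $\lambda$ is the exponential weight factor of Berndtsson and Andersson \cite{BeAn}. Retractions onto a slice which dilate the other variables occur in Lempert's work on $\ell_1$ \cite[Proposition 6.2]{Le}. The passage from a Cauchy integral to fiber algebras is Gamelin's use of Vitushkin's localization operator \cite{Ga1,Ga2}. The counterexamples start from the known fact, studied by Mazet among others, that a quadratic form on a hyperplane need not have an extension of the same norm. We detect this with an alternating measure on a closed path, as in \cite{DiSt}, and amplify it by taking products.

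Section \ref{sec:cauchy} contains the weighted Cauchy integral. In section \ref{sec:solution} we adapt it to the sets $B_j(\eps)$ and prove Theorem \ref{thm:local}. Section \ref{sec:powers} provides the finite-dimensional obstruction behind the counterexamples. The remaining theorems are proved in section \ref{sec:about}.

\section{Cauchy's Integral Formula with a Dilation as Weight}\label{sec:cauchy}

We write $D(b,R)$ for open discs in $\C$, $\D=D(0,1)$, and $dA$ for area measure. The derivative $\partial/\partial\ol t$ is taken in the sense of distributions, all other variables being fixed. Recall that a bounded function on an open subset of a Banach space is holomorphic if it is holomorphic along complex lines (see \cite{Mu}). By the theorems of Weyl and Hartogs, a bounded continuous function $u(t,z)$ is therefore holomorphic if it is holomorphic in $z$ and $\partial u/\partial\ol t=0$.

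Fix $1<p<\infty$. For a complex Banach space $Y$, put
$$\Omega:=\{(t,y)\in\C\times Y: |t|^p+\|y\|^p<1\}.$$

\begin{thm}\label{thm:cauchy}
Let $\rho>0$ and let $V\subset\C^m$ be open, $m\ge0$. Let $\beta(w,t,y)$ be bounded and continuous on $V\times\rho\Omega$, and holomorphic in $(w,y)$. Then there is a continuous function $u$ on $V\times\rho\Omega$, holomorphic in $(w,y)$, such that
$$\frac{\partial u}{\partial\ol t}=\beta\qquad\text{and}\qquad \sup|u|\le2\rho\sup|\beta|.$$
\end{thm}

Two lemmas are needed. The first describes the weight. Let
$$\psi(t):=-\tfrac1p\log(1-|t|^p),\qquad t\in\D,$$
so that $\Omega=\{(t,y):t\in\D,\ \|y\|e^{\psi(t)}<1\}$. For $\zeta,t\in\D$, let
\begin{align*}
\lambda(\zeta,t)&:=\exp\Big(2\frac{\partial\psi}{\partial\zeta}(\zeta)\,(t-\zeta)\Big),\\
\Delta(\zeta,t)&:=\psi(t)-\psi(\zeta)-2\re\Big(\frac{\partial\psi}{\partial\zeta}(\zeta)\,(t-\zeta)\Big).
\end{align*}

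\begin{lem}\label{lem:weight}
The functions $\lambda$ and $\Delta$ are continuous on $\D\times\D$. The function $\lambda$ is holomorphic in $t$, and $\lambda(t,t)=1$. We have $\Delta\ge0$, with equality only for $t=\zeta$. For any vector $y$ in a normed space,
\begin{equation}\label{eq:transport}
\|\lambda(\zeta,t)y\|\,e^{\psi(\zeta)}=e^{-\Delta(\zeta,t)}\,\|y\|\,e^{\psi(t)}.
\end{equation}
\end{lem}

\begin{proof}
The function $|t|^p$ is strictly convex and of class $C^1$, and $s\mapsto-\log(1-s)$ is convex and strictly increasing. So $\psi$ is strictly convex and of class $C^1$. As $\Delta(\zeta,\cdot)$ is the difference between $\psi$ and its tangent plane at $\zeta$, it is positive away from $\zeta$. Finally, \eqref{eq:transport} is the identity $\log|\lambda|=\psi(t)-\psi(\zeta)-\Delta$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $Z$ be a complex Banach space, $W\subset\C\times Z$ open, and $S$ an open disc of radius $R$. Let $\Gamma(\zeta;t,z)$ be bounded and continuous on $S\times W$, and holomorphic in $(t,z)$. Then
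$$u(t,z):=\frac1\pi\int_S\frac{\Gamma(\zeta;t,z)}{t-\zeta}\,dA(\zeta)$$
is continuous on $W$ and holomorphic in $z$, and $|u|\le2R\sup|\Gamma|$. The derivative $\partial u/\partial\ol t$ is the function which equals $\Gamma(t;t,z)$ for $t\in S$ and vanishes for $t\notin S$.
\end{lem}

\begin{proof}
The integral of $|t-\zeta|^{-1}$ over any disc of radius $r$ is at most $2\pi r$. This gives the bound. It also gives continuity, by dominated convergence after a small disc around $t$ has been removed. Holomorphy in $z$ follows from the theorems of Fubini and Morera.

Fix $z$, and let $\varphi$ be a test function on $\{t:(t,z)\in W\}$. Cauchy's formula for the compactly supported smooth function $\varphi\,\Gamma(\zeta;\cdot,z)$ reads
$$-\frac1\pi\int\frac{\Gamma(\zeta;t,z)}{t-\zeta}\,\frac{\partial\varphi}{\partial\ol t}(t)\,dA(t)=\varphi(\zeta)\,\Gamma(\zeta;\zeta,z),$$
where the right hand side is zero outside the support of $\varphi$. Integration over $\zeta\in S$ proves the last claim.
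\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
By scaling we may assume $\rho=1$. If $(t,y)\in\Omega$, then \eqref{eq:transport} shows that $(\zeta,\lambda(\zeta,t)y)\in\Omega$ for every $\zeta\in\D$. So Lemma \ref{lem:kernel} applies to
\begin{equation}\label{eq:op}
u(w,t,y):=\frac1\pi\int_\D\frac{\beta\big(w,\zeta,\lambda(\zeta,t)y\big)}{t-\zeta}\,dA(\zeta).
\end{equation}
Since $\lambda(t,t)=1$, it gives $\partial u/\partial\ol t=\beta$.
\end{proof}

If $\beta$ is homogeneous of degree $k$ in $y$, then \eqref{eq:op} is the operator \eqref{eq:ru} with $\lambda(\zeta,t)$ in place of $t/\zeta$.

\section{Local Solution of $\dq$, One Coordinate at a Time}\label{sec:solution}

Let $X=\ell_p(\Lambda)$ and $x\in\ol B$, and fix $1\le j\le n$. We split the variables as $z=(w,t,y)$, where $w=(z_1,\dots,z_{j-1})$, $t=z_j$, and $y$ collects the other coordinates. Let $a=(x_1,\dots,x_{j-1})$ and $b=x_j$. Double bars denote $\ell_p$-norms, and $|w|$ is the maximum norm. For $j=1$ the variable $w$ is absent.

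Theorem \ref{thm:cauchy} cannot simply be iterated, because the dilation moves $w$ out of the neighborhood of $a$ to which it has already been confined. We therefore proceed in two steps. For $t$ near $b$ the dilation is close to the identity, and we let it act on $w$, too. By strict convexity, the resulting solution extends beyond the ball away from the support of the data. This leaves enough room to correct it by a second integral in which $w$ is only a parameter.

\begin{thm}\label{thm:solution}
Let $0<\eps<1$ and $G\in H^\infty(B_j(\eps))$. Then there are $\eps'\in(0,\eps)$, a function $\chi\in C^\infty_{c}(D(b,\eps))$ with $\chi=1$ near $b$, and a bounded continuous function $u$ on $B_{j-1}(\eps')$, holomorphic in $(w,y)$, such that
$$\frac{\partial u}{\partial\ol t}=\beta:=\frac{G}{t-b}\,\frac{\partial\chi}{\partial\ol t}.$$
Here $\beta$ is extended by zero.
\end{thm}

\begin{proof}
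Suppose first that $|b|=1$. Then $a=0$, and $B\cap\{|t-b|<R\}$ is contained in $B_j(\eps)$ if $R<\eps$ is small. Take $\chi$ with support in $D(b,R)$. Then $\beta$ is bounded and continuous on all of $B$. We apply Theorem \ref{thm:cauchy} with $m=0$ and with $(w,y)$ in the role of $y$.

From now on let $|b|<1$. Choose $0<R<\eps/3$ so small that $\ol{D(b,3R)}\subset\D$ and
$$|\lambda(\zeta,t)-1|<\eps/4\qquad\text{for }\zeta,t\in\ol{D(b,3R)}.$$
Take $\chi\in C^\infty_{c}(D(b,R))$ with $\chi=1$ near $b$.

\emph{First step.} By Lemma \ref{lem:weight},
$$\gamma:=\min\{\Delta(\zeta,t): |\zeta-b|\le R,\ 2R\le|t-b|\le3R\}>0.$$
Consider the open sets
\begin{align*}
W_1&:=\{|w-a|<\eps/2,\ \ |t-b|<3R,\ \ \|(w,y)\|e^{\psi(t)}<1\},\\
W_2&:=\{|w-a|<\eps/2,\ \ 2R<|t-b|<3R,\ \ \|(w,y)\|e^{\psi(t)}<e^\gamma\}.
\end{align*}
Let $(w,t,y)\in W_1\cup W_2$, $\zeta\in D(b,R)$ and $\lambda=\lambda(\zeta,t)$. Then $(\lambda w,\zeta,\lambda y)\in B$ by \eqref{eq:transport}, and
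$$|\lambda w-a|\le|\lambda-1|\,|w|+|w-a|<\frac\eps4\cdot\frac32+\frac\eps2<\eps .$$
So this point lies in $B_j(\eps)$, and we can define on $W_1\cup W_2$
$$u_1(w,t,y):=\frac1\pi\int_{D(b,R)}\frac{G(\lambda w,\zeta,\lambda y)}{(\zeta-b)(t-\zeta)}\,\frac{\partial\chi}{\partial\ol\zeta}(\zeta)\,dA(\zeta).$$
By Lemma \ref{lem:kernel}, $u_1$ is bounded, continuous and holomorphic in $(w,y)$, and $\partial u_1/\partial\ol t=\beta$ on $W_1$.

\emph{Second step.} Choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
(e^{p\gamma}-1)(1-|t|^p)\ge2\eta\qquad\text{for }|t-b|\le3R.
\end{equation}
Then choose $\eps'<\eps/2$ such that $\big|\|w\|^p-\|a\|^p\big|<\eta$ on $V:=\{|w-a|<\eps'\}$. Let
$$\Omega':=\{(t,y): |t|^p+\|y\|^p<1-\|a\|^p+\eta\},$$
which is a dilate of $\Omega$. We have $B_{j-1}(\eps')\subset V\times\Omega'$. On the other hand, the points of $V\times\Omega'$ satisfy $\|(w,y)\|^p<1-|t|^p+2\eta$. Hence \eqref{eq:eta} gives
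$$(V\times\Omega')\cap\{2R<|t-b|<3R\}\subset W_2 .$$
Take $\chi_1\in C^\infty_{c}(D(b,3R))$ with $\chi_1=1$ near $\ol{D(b,2R)}$. By the last inclusion,
$$\beta_2:=u_1\,\frac{\partial\chi_1}{\partial\ol t},$$
extended by zero, is bounded and continuous on $V\times\Omega'$, and holomorphic in $(w,y)$. Theorem \ref{thm:cauchy} yields a bounded continuous solution $u_2$ of $\partial u_2/\partial\ol t=\beta_2$ on $V\times\Omega'$ which is holomorphic in $(w,y)$. On $B_{j-1}(\eps')$ we put $u:=\chi_1u_1-u_2$. Then $\partial u/\partial\ol t=\chi_1\beta+\beta_2-\beta_2=\beta$.
\end{proof}

\begin{lem}\label{lem:step}
For $1\le j\le n$, restriction induces an isomorphism
$$\A_{j-1}/(z_j-x_j)\A_{j-1}\ \cong\ \A_j/(z_j-x_j)\A_j .$$
\end{lem}

\begin{proof}
Let $G\in H^\infty(B_j(\eps))$, and take $\chi$ and $u$ from Theorem \ref{thm:solution}. The function
$$\widetilde G:=\chi G-(t-b)u$$
is bounded and continuous on $B_{j-1}(\eps')$, is holomorphic in $(w,y)$, and satisfies $\partial\widetilde G/\partial\ol t=0$. So it defines an element of $\A_{j-1}$. For $t$ near $b$ we have $\chi=1$ and $\beta=0$. Thus $u$ defines an element of $\A_j$, and $G=\widetilde G+(t-b)u$ in $\A_j$. This proves surjectivity.

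Now let $F\in\A_{j-1}$ be a multiple of $t-b$ in $\A_j$. For small $\eps$ we then have $F\in H^\infty(B_{j-1}(\eps))$ and $F=(t-b)h$ on $B_j(\eps)$, with $h\in H^\infty(B_j(\eps))$. The quotient $F/(t-b)$ continues $h$ holomorphically to $B_{j-1}(\eps)$, and it is bounded by $\sup|F|/\eps$ outside $B_j(\eps)$. This proves injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The isomorphism of Lemma \ref{lem:step} maps the class of each $z_i-x_i$ to the class of the same function. It therefore induces an isomorphism between the quotients of $\A_{j-1}$ and of $\A_j$ by the ideals generated by $z_1-x_1,\dots,z_n-x_n$. Compose these for $j=1,\dots,n$.
\end{proof}

\section{Powers of a Polynomial Modulo a Linear Function}\label{sec:powers}

We turn to general norms. The following result says that a polynomial can be small on a hyperplane although one of its high powers has no comparably small extension. Put
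$$\theta:=\frac9{25},\qquad\text{and note that}\qquad \frac{101}{100}\,\theta<\frac1e .$$

\begin{thm}\label{thm:powers}
There are a finite-dimensional complex vector space $E$, a norm $N$ on $\C\times E$ with $N(\omega,\xi)\ge N(\omega,0)=|\omega|$, and a homogeneous polynomial $Q$ of degree four on $E$ with the following properties. For $k\ge1$ and $y=(\xi_1,\dots,\xi_k)\in E^k$, let
$$N_k(\omega,y):=\Big(\frac1k\sum_{i=1}^kN(\omega,\xi_i)^4\Big)^{1/4},\qquad Q_k(y):=\frac1k\sum_{i=1}^kQ(\xi_i).$$
Then
\begin{equation}\label{eq:small}
|Q_k(y)|\le\theta\,N_k(0,y)^4\le\theta\,\big(N_k(\omega,y)+|\omega|\big)^4,
\end{equation}
and every holomorphic function $g$ on $\{N_k<1\}$ satisfies
\begin{equation}\label{eq:large}
\sup_{N_k(\omega,y)<1}\big|Q_k(y)^k-\omega\,g(\omega,y)\big|\ \ge\ e^{-k}.
\end{equation}
\end{thm}

The building block is a bilinear form. Index the coordinates of $\C^6$ by $s\in\Z/6\Z$, and let $[s]\in\{0,\dots,5\}$ be the representative of $s$. Let $\mathbf e_s$ be the unit vectors, and put
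$$\mathbf m:=\tfrac16(1,\dots,1),\qquad Z:=\Big\{\sigma\in\C^6:\sum_s\sigma_s=0\Big\},\qquad d_s:=\mathbf e_s-\mathbf m\in Z.$$
On $Z\times Z$ we define a form $q$ and a signed measure $\mu$ by
$$q(\sigma,\tau):=\frac25\sum_{s,r}[s-r]\,\sigma_s\tau_r,\qquad
\mu:=\frac1{12}\sum_s\big(\delta_{(d_{s-1},d_s)}-\delta_{(d_s,d_s)}\big).$$

\begin{lem}\label{lem:form}
We have $|q(\sigma,\tau)|\le\frac35\|\sigma\|_1\|\tau\|_1$ on $Z\times Z$. The measure $\mu$ has total variation $1$, it annihilates every function of $\sigma$ alone and every function of $\tau$ alone, and $\int q\,d\mu=1$.
\end{lem}

\begin{proof}
Let $c_s:=\sum_r[s-r]\tau_r$. Then
$$c_s-c_{s-1}=\sum_{r\ne s}\tau_r-5\tau_s=-6\tau_s .$$
So the $c_s$ are the vertices of a closed polygon in $\C$ of length $L=6\|\tau\|_1$. Take two points $c',c''$ which divide it into arcs of equal length, and let $c$ be their midpoint. Then
$$|c_s-c|\le\tfrac12\big(|c_s-c'|+|c_s-c''|\big)\le L/4 .$$
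Since $\sum\sigma_s=0$, we obtain
$$|q(\sigma,\tau)|=\frac25\Big|\sum_s\sigma_s(c_s-c)\Big|\le\frac25\cdot\frac64\,\|\sigma\|_1\|\tau\|_1 .$$

The twelve points in the definition of $\mu$ are distinct, and both marginals of $\mu$ vanish. Each row and each column of the matrix $([s-r])$ has sum $15$, which gives $q(d_s,d_r)=\frac25[s-r]-1$. Hence $q(d_{s-1},d_s)=1$ and $q(d_s,d_s)=-1$, so that $\int q\,d\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:powers}]
Let $E:=Z^4$. For $\xi=(\sigma^1,\dots,\sigma^4)\in E$ put
$$N(\omega,\xi):=\max_{1\le l\le4}\|\omega\mathbf m+\sigma^l\|_1,\qquad Q(\xi):=q(\sigma^1,\sigma^2)\,q(\sigma^3,\sigma^4).$$
The coordinates of $\omega\mathbf m+\sigma^l$ add up to $\omega$. So $N$ is a norm, and $N(\omega,\xi)\ge|\omega|=N(\omega,0)$. Lemma \ref{lem:form} gives $|Q(\xi)|\le\theta N(0,\xi)^4$. Averaging and the triangle inequality yield \eqref{eq:small}.

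Let $\nu$ be the product of $2k$ copies of $\mu$, a measure of total variation $1$ on $E^k=Z^{4k}$. Since $\mathbf m+d_s=\mathbf e_s$, we have $N_k(1,y)=1$ on its support. By Lemma \ref{lem:form} and Fubini's theorem, $\nu$ annihilates every function that is independent of one of the $4k$ vector variables. This has two consequences. First, $\nu$ annihilates all monomials of degree less than $4k$. Second, in the expansion
$$Q_k^k=k^{-k}\sum_{i_1,\dots,i_k}Q(\xi_{i_1})\cdots Q(\xi_{i_k})$$
only the permutations $(i_1,\dots,i_k)$ of $(1,\dots,k)$ contribute to the integral. Therefore
$$\int Q_k^k\,d\nu=\frac{k!}{k^k}\ge e^{-k}.$$

Let $M$ be the supremum in \eqref{eq:large}. The homogeneous part of degree $4k$ in the Taylor series of $Q_k^k-\omega g$ is $Q_k^k-\omega g'$, where $g'$ is homogeneous of degree $4k-1$. By Cauchy's estimate on lines through the origin, it is bounded by $M$ on $\{N_k\le1\}$. As $g'(1,\cdot)$ has degree less than $4k$, we get
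$$M\ge\Big|\int\big(Q_k(y)^k-g'(1,y)\big)\,d\nu(y)\Big|\ge e^{-k}.$$
This proves \eqref{eq:large}.
\end{proof}

\section{About Theorems \ref{thm:main}, \ref{thm:fail} and \ref{thm:fail'}}\label{sec:about}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\in H^\infty(B)$ and $\phi\in M_x$, and suppose that $\phi(f)\notin\Cl(f,x)$. Subtracting a constant, we may assume $\phi(f)=0$. Then $|f|$ is bounded away from zero on the intersection of $B$ with some weak neighborhood of $x$. On $\ol B$ the weak topology is that of coordinatewise convergence. So, for suitable coordinates $z_1,\dots,z_n$, the function $f$ is invertible in $\A_n$. By Theorem \ref{thm:local} there are $g,h_1,\dots,h_n\in H^\infty(B)$ with
$$fg+\sum_{i=1}^n(z_i-x_i)h_i=1 .$$
Applying $\phi$ gives $0=1$, a contradiction.
\end{proof}

As observed in \cite{ACGLM}, a cluster value theorem amounts to a corona theorem in which only one of the data is arbitrary. In our case it reads:

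\begin{cor}
Let $X=\ell_p(\Lambda)$, $1<p<\infty$. Let $g_1,\dots,g_m$ belong to the closed subalgebra of $H^\infty(B)$ generated by $1$ and $X^*$, and let $f\in H^\infty(B)$. If $|f|+\sum|g_i|$ is bounded away from zero on $B$, then $f,g_1,\dots,g_m$ generate the unit ideal of $H^\infty(B)$.
\end{cor}

\begin{proof}
Otherwise they are all annihilated by a character $\phi$, say $\phi\in M_x$. The $g_i$ extend weakly continuously to $\ol B$, and $g_i(x)=\phi(g_i)=0$. By Theorem \ref{thm:main} there is a net in $B$, converging weakly to $x$, along which $f$ tends to $0$. This contradicts the lower bound.
\end{proof}

The counterexamples rest on the following consequence of Gelfand's formula.

\begin{lem}\label{lem:gelfand}
Let $J$ be an ideal in a commutative unital Banach algebra $H$, and let $f\in H$ satisfy $\dist(f^k,J)\ge e^{-k}$ for all large $k$. Then some character $\phi$ of $H$ vanishes on $J$ and has $|\phi(f)|\ge1/e$.
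\end{lem}

\begin{proof}
The algebra $H/\ol J$ is nonzero, and the class of $f$ in it has spectral radius at least $1/e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
We attach to the ball a sequence of thin, well separated faces, the $k$-th of which is a copy of $\{N_k\le1\}$.

\emph{The norm.} By a theorem of Day \cite{Da} there are $x_\alpha\in X$ and $x_\alpha^*\in X^*$, $\alpha=0,1,2,\dots$, all of norm one, with $x_\alpha^*(x_{\alpha'})=\delta_{\alpha\alpha'}$. The usual proof applies to complex scalars. Indeed, if $E_1$ is a finite-dimensional subspace, then every subspace of larger dimension contains a unit vector at distance $1$ from $E_1$ \cite[Lemma 2.c.8]{LT}. One applies this to the span of $x_0,\dots,x_\alpha$ and the common kernel of $x_0^*,\dots,x_\alpha^*$, and then uses the Hahn--Banach theorem. For $X=\ell_p$ we take the unit vector basis.

Divide the indices $\alpha\ge1$ into consecutive finite sets $\{\alpha_k\}\cup A_k$, $k\ge1$, where $\alpha_k\notin A_k$ and $A_k$ has $\dim E^k$ elements. Let $S_k$ be a linear isomorphism of $E^k$ onto the span of $\{x_\alpha:\alpha\in A_k\}$, scaled so that $\|S_ky\|\le\eps$ whenever $N_k(\omega,y)\le1$. For $z\in X$ put
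$$\omega(z):=\frac{x_0^*(z)}{\eps},\qquad t_k(z):=x^*_{\alpha_k}(z),\qquad
y_k(z):=S_k^{-1}\sum_{\alpha\in A_k}x_\alpha^*(z)x_\alpha .$$
Let $F_0:=(1-\eps)\ol B$, and for $k\ge1$ let
$$F_k:=\{t\,x_{\alpha_k}+\eps\omega\,x_0+S_ky:\ |t|\le1,\ N_k(\omega,y)\le1\}.$$
On $F_k$ the maps $t_k,\omega,y_k$ return the parameters $t,\omega,y$, and $t_l=0$ for $l\ne k$. All these sets are convex, balanced and contained in $(1+2\eps)\ol B$. Let $K$ be the convex hull of their union. Its Minkowski functional is an equivalent norm. The open unit ball $B'=\bigcup_{0<r<1}rK$ lies between $(1-\eps)B$ and $(1+2\eps)B$.

\emph{The function.} Let $C_k$ be the supremum of $N_k(\omega(z),y_k(z))$ over $z\in K$. Choose positive integers $n_k$ so large that the numbers $L_k:=\eps n_k-4C_k$ satisfy $\sum_k e^{-L_k/2}\le1/100$. In particular $L_k>0$. Define the polynomials
$$f_k(z):=t_k(z)^{n_k}\,Q_k(y_k(z)).$$
Write $z\in K$ as a finite convex combination $z=\sum_{l\ge0}m_lz^{(l)}$ with $z^{(l)}\in F_l$, and put $s_k:=1-m_k$. For $k\ge1$ we have
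$$|t_k(z)|\le m_k+(1-\eps)m_0\le1-\eps s_k,\qquad N_k(\omega(z),y_k(z))\le1+C_ks_k .$$
With \eqref{eq:small} this gives
$$|f_k(z)|\le\theta\,e^{-\eps n_ks_k}\big(1+|\omega(z)|+C_ks_k\big)^4\le\theta\,\big(1+|\omega(z)|\big)^4e^{-L_ks_k}.$$
At most one index $k$ has $s_k<1/2$. Hence
\begin{equation}\label{eq:sum}
\sum_{k\ge1}|f_k(z)|\le\frac{101}{100}\,\theta\,\big(1+|\omega(z)|\big)^4\qquad\text{for } z\in K .
\end{equation}
The series $f:=\sum f_k$ thus converges pointwise on $B'$, with uniformly bounded partial sums. By Vitali's theorem on complex lines, $f\in H^\infty(B')$.

\emph{The character.} Let $J_n\subset H^\infty(B')$ be the ideal generated by $x_0^*,\dots,x_n^*$. Let $k$ be so large that $\{\alpha_k\}\cup A_k$ contains none of the indices $1,\dots,n$. The points of $F_k$ with $|t|<1$ and $N_k(\omega,y)<1$ belong to $B'$. On this set $f=t^{n_k}Q_k(y)$, and every $h\in J_n$ has the form $\omega\,g(t,\omega,y)$ with $g$ holomorphic. For fixed $0<t<1$, estimate \eqref{eq:large} gives
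$$\sup_{B'}|f^k-h|\ge t^{kn_k}e^{-k}.$$
Letting $t\to1$, we find $\dist(f^k,J_n)\ge e^{-k}$. By Lemma \ref{lem:gelfand} there is a character $\phi_n$ which vanishes on $J_n$ and has $|\phi_n(f)|\ge1/e$. Let $\phi$ be an accumulation point of the sequence $(\phi_n)$ in the spectrum. Then $|\phi(f)|\ge1/e$, and $\phi(x_\alpha^*)=0$ for all $\alpha$.

Let $x:=\phi|_{X^*}$. Along any net in $B'$ that converges weak-star to $x$, the function $\omega$ tends to $0$. By \eqref{eq:sum}, all elements of $\Cl(f,x)$ have modulus at most $\frac{101}{100}\theta<1/e$. So $\phi(f)\notin\Cl(f,x)$. For $X=\ell_p$, $1<p<\infty$, the $x_\alpha^*$ span a dense subspace of $X^*$, and therefore $x=0$.
\end{proof}

If we are free to choose the space, the factors $t_k^{n_k}$ are not needed, and a single polynomial suffices.

\begin{proof}[Proof of Theorem \ref{thm:fail'}]
With $E$, $N$ and $Q$ from Theorem \ref{thm:powers}, let $X:=\C\times L^4([0,1];E)$ and
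$$\|(\omega,y)\|:=\Big(\int_0^1N(\omega,y(s))^4\,ds\Big)^{1/4},\qquad f(\omega,y):=\int_0^1Q(y(s))\,ds .$$
Since $E$ has finite dimension, $X$ is isomorphic to $L^4[0,1]$. The function $f$ is a homogeneous polynomial of degree four. By \eqref{eq:small} for $k=1$,
\begin{equation}\label{eq:last}
|f(\omega,y)|\le\theta\,\|(0,y)\|^4\le\theta\,(1+|\omega|)^4\qquad\text{on } B .
\end{equation}
In particular $f\in A_u(B)$.

The pairs $(\omega,y)$ for which $y$ is constant on each interval $(\frac{i-1}k,\frac ik)$ form an isometric copy of $(\C\times E^k,N_k)$, and on it $f=Q_k$. Let $H$ be $A_u(B)$ or $H^\infty(B)$. Then \eqref{eq:large} shows that $\dist(f^k,\omega H)\ge e^{-k}$ for all $k$. Lemma \ref{lem:gelfand} gives a character $\phi$ of $H$ with $\phi(\omega)=0$ and $|\phi(f)|\ge1/e$. By \eqref{eq:last}, the cluster values of $f$ at $\phi|_{X^*}$ have modulus at most $\theta<1/e$. So \eqref{eq:cvt} fails at this point.
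\end{proof}

\end{document}
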